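# Long Range Scattering for the Maxwell–Schrödinger System: Failure of Asymptotic Completeness for Smooth Localized Solutions

Claude

*Autonomous unpublished manuscript*

**Abstract.** The modified wave operators of the Maxwell–Schrödinger system in space dimension 3 produce solutions that disperse like free ones, up to a phase. We prove that they do not produce all smooth localized solutions. We construct solutions with Schwartz data and arbitrarily small charge whose wave function decays exactly like $t^{-1}$ in $L^\infty$, instead of $t^{-3/2}$. Whatever the phase correction, these solutions have no asymptotic state with Fourier transform in $L^3$, and a fortiori none with Fourier transform in $H^{1/2}$. They converge to a self-similar state that moves slightly faster than light and is bound by its own Cherenkov field.

AMS Classification: Primary 35P25. Secondary 35B40, 35C06, 35Q40.

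Key words: Long range scattering, asymptotic completeness, Maxwell–Schrödinger system, self-similar solutions.

## 1. Introduction

We consider the large time behaviour of the Maxwell–Schrödinger (MS) system in $\mathbb R^{3+1}$,
$$
\begin{cases}
i\partial_tu=-\tfrac12(\nabla-iA)^2u+A_0u,\\
\Box A_0-\partial_t(\partial_tA_0+\nabla\cdot A)=|u|^2,\\
\Box A+\nabla(\partial_tA_0+\nabla\cdot A)=\operatorname{Im}\bar u(\nabla-iA)u .
\end{cases}\tag{1.1}
$$
The system is gauge invariant. In the Coulomb gauge it is globally well posed in Sobolev spaces [15], and even in the energy space [2].

Its scattering theory is of long range type. Modified wave operators were constructed by Tsutsumi [18], Shimomura [16] and Ginibre and Velo [6] for small Schrödinger data. The size restriction was removed by Ginibre and Velo, first for a vanishing asymptotic magnetic field [5] and then in general [7]. The Lorenz gauge is treated in [12]. In all these works the asymptotic state $u_+$ has a bounded and fairly regular Fourier transform $w_+$, and the solution satisfies
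$$
\big\|\,t^{3/2}|u(t,t\,\cdot)|-|w_+|\,\big\|_{L^2}\to0 .\tag{1.2}
$$

This leaves the question of asymptotic completeness: does every smooth localized solution behave in this way? For small data, modified scattering is known for the Hartree equation [8] and for the Maxwell–Dirac system [11]. For large data one might expect the same answer for (1.1), since the energy is positive and like charges repel.

We prove that the answer is negative. There are solutions with Schwartz data for which $t\|u(t)\|_{L^\infty}$ has a positive limit and (1.2) fails for every $w_+\in L^3$. The precise statement is Proposition 8.1. It concerns $|u|$ only, so no choice of gauge or phase correction can alter it. We do not exclude that these solutions scatter in $L^2$ to a state with a singularity of order $|v-c|^{-1}$ at one velocity $c$.

The reason is that the Schrödinger equation allows velocities above that of light, and at such velocities the magnetic attraction of comoving charges exceeds their electric repulsion. A bound packet then forms and is slowed by its Cherenkov radiation (compare [4] for a classical tracer particle). In the decelerating frame it loses charge by tunnelling. We find a regime in which this loss is exactly self-similar.

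Several ideas are borrowed. The phase and amplitude variables and the Cauchy problem at infinity follow [5]. The balance between an exponentially small flux and a scaling law is modelled on the construction of slightly supercritical blow up for the nonlinear Schrödinger equation [1, 14]. Shooting in finitely many unstable directions is used as in [13].

Section 2 describes the construction heuristically and Section 3 collects preliminary estimates. Sections 4 to 6 construct the self-similar profile. Section 7 constructs a localized approximate solution of (1.1) converging to it. Section 8 corrects that into an exact solution and states the final result.

We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the $L^2$ norm and scalar product, $\langle y\rangle=(1+|y|^2)^{1/2}$, and $z_\pm=\max(\pm z,0)$. The letter $\chi$ denotes smooth cutoffs, and $C,c_0$ denote large and small positive constants that may change from line to line.

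## 2. Heuristics and formal computations

Fix a velocity $c=(c_1,0,0)$ with $c_1^2=1+\mu^2$. Set
$$
\tau=\log t,\qquad v=x/t,\qquad y=t^{1/2}(v-c),\qquad \mathcal D=\partial_\tau+\tfrac12y\cdot\nabla .
$$
Thus $\mathcal D$ differentiates along the rays $v=\text{const}$. With
$$
u=t^{-1}e^{ix^2/2t}W(\tau,y),\qquad B=t^{1/2}A,\qquad V=t(A_0-v\cdot A),\tag{2.1}
$$
the Schrödinger equation and the four-current become
$$
i(\mathcal D+\tfrac12)W=-\tfrac12(\nabla-iB)^2W+VW,\qquad J=t^{-2}(\rho,\ v\rho+t^{-1/2}j_B),\tag{2.2}
$$
where $\rho=|W|^2$ and $j_B=\operatorname{Im}\bar W(\nabla-iB)W$.

Write $y=(z,X)\in\mathbb R\times\mathbb R^2$ and let
$$
K(y)=(z^2-\mu^2|X|^2)^{-1/2}\,1_{\{z<-\mu|X|\}} .
$$
In the coordinates $x'=x-ct$, the retarded solution of $\Box a=\sigma$ is
$$
a(t,x')=\frac1{4\pi}\sum_\pm\int K(x'-x'')\,\sigma(t-d_\pm,x'')\,dx'',\qquad 0\le d_\pm\le C_\mu|x'-x''| .\tag{2.3}
$$
This follows by integrating $\delta(t^2-|x|^2)/2\pi$ over $t$ at fixed $x'$. For bounded $y$, the delays and the potential $B$ are negligible as $t\to\infty$. Stationary solutions of the limiting equation satisfy
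$$
-\tfrac12\Delta W_0-\tfrac i2(y\cdot\nabla+1)W_0+V_0W_0=0,\qquad V_0=-\frac{\mu^2}{2\pi}K*|W_0|^2+\text{const}.\tag{2.4}
$$

We solve (2.4) for small $\mu$. After a rescaling, a translation and a Galilei transformation, it becomes
$$
\big(-\tfrac12\Delta-ib(y\cdot\nabla+1)+E-Fz\big)U-\Lambda^{-1}(K*|U|^2)\,U=0,\qquad \Lambda\simeq\log(1/\mu),\tag{2.5}
$$
with free parameters $b,E,F$.

As $\mu\to0$, the kernel $K/\Lambda$ tends to $\delta(z)$. This produces the soliton $\operatorname{sech}z$ in the longitudinal direction. The corrections of order $1/\Lambda$ bind it transversally and exert a drag, which the Stark term $Fz$ must balance. The soliton then leaks forward at a rate of about $e^{-2/(3F)}$, and $b$ must match that rate. The charge that has leaked forms a narrow beam along the positive $z$ axis.

The outcome is the following preview of Proposition 8.1.

**Proposition 2.1.** *For small $\mu$, equation (2.4) has a nonzero solution $W_0$, and (1.1) has solutions with Schwartz data such that $t|u(t,ct+t^{1/2}y)|\to|W_0(y)|$ uniformly in $y$.*

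## 3. Notation and preliminary estimates

We denote by $\|\cdot\|_{p,q}$ the norm of $L^p_zL^q_X$. We put $\nabla_\mu=(\mu\partial_z,\nabla_X)$ and
$$
\|\rho\|_{(s)}=\||\nabla_X|^s\rho\|_{1,2},\qquad \|W\|_{\mathcal X^k_p}=\|W\|_{2,p}+\|\nabla W\|_{H^{k-1}}\quad(4<p<\infty).
$$
For $k\ge3$, the Sobolev and Hölder inequalities give
$$
\|W\|_{2,\infty}\lesssim\|W\|_{\mathcal X^3_p},\qquad \sum_{1\le l\le k}\|\nabla^l(W_1W_2)\|_{(0)}\lesssim\|W_1\|_{\mathcal X^k_p}\|W_2\|_{\mathcal X^k_p}.\tag{3.1}
$$
For $s<1$, multiplication by $\chi(y/R)$ is uniformly bounded for $\|\cdot\|_{(s)}$ and tends strongly to the identity as $R\to\infty$.

For a function of one variable let $I_\rho(z,l)=\int_l^\infty\rho(z+u)(u^2-l^2)^{-1/2}du$. Then
$$
K*\rho(z,X)=\int I_{\rho(\cdot,X')}(z,\mu|X-X'|)\,dX' .
$$

**Lemma 3.1.**

*(1) For $0\le s<1$ and $2/r=1-s$, one has $\|\nabla K*\rho\|_{\infty,r}\lesssim\mu^{-2}\|\rho\|_{(s)}$. For $s>0$ this defines $K*\rho$ up to a constant, and*
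$$
|K*\rho(y)-K*\rho(0)|\lesssim\mu^{-2}|y|^s\|\rho\|_{(s)} .
$$

*(2) Let $\mathcal B\rho(z)=-\int_0^\infty\log(2u)\rho'(z+u)\,du$. For Schwartz $\rho$,*
$$
I_\rho=\rho\log(1/l)+\mathcal B\rho+O(l^{1/2}),\qquad I_\rho=\rho\log_+(1/l)+O(1),
$$
$$
|\partial_lI_\rho|+|\partial_zI_\rho|\lesssim l^{-1}\langle l\rangle^{1/2}\|\rho'\|_{(L^1\cap L^\infty)(z+l,\infty)} .
$$
*The map $\rho\mapsto I_\rho(\cdot,l)$ is a Fourier multiplier with symbol $\log_+(1/(l|k|))+O(1)$.*

*(3) Let $\psi$ be supported in the unit ball with bounded $C^2$ norm, and let $\Lambda\simeq\log(1/\mu)$. Then $K*\psi$ vanishes for $z+\mu|X|>2$, it is $O(\Lambda\langle z\rangle^{-1})$ for $\mu|X|\le2$, and*
$$
\Lambda^{-1}|\nabla_\mu K*\psi|\lesssim\langle X\rangle^{-1}1_{\{|z|+\mu|X|\le12\}}+\mu\langle z\rangle^{-1/2}\langle z+\mu|X|\rangle^{-3/2}.\tag{3.2}
$$
*On the support, the right side is $O(\langle y\rangle^{-1/2}\langle z+\mu|X|\rangle^{-1})$.*

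**Proof.** We have $(\mu^2\partial_z^2-\Delta_X)K=2\pi\delta$. Part (1) is the energy inequality for this wave operator, with $-z$ as time, followed by the Sobolev and Bernstein inequalities.

For (2), use $I_\rho=-\int_l^\infty\rho'(z+u)\operatorname{arccosh}(u/l)\,du$. The symbol is a Hankel function of $lk$.

For (3), use (2) near the cone $z=-\mu|X|$, and differentiate $K$ inside the cone. ∎

**Lemma 3.2.** *Let $V$ be real, $b>0$ and $j=\operatorname{Im}\bar W\nabla W$. If*
$$
i\big(\partial_\tau+b(y\cdot\nabla+1)\big)W=-\tfrac12\Delta W+VW+S,
$$
*then*
$$
\big(\partial_\tau+b(y\cdot\nabla+1)\big)|W|\le\tfrac12|\Delta W|+|S|,\tag{3.3}
$$
$$
\big(\partial_\tau+b(y\cdot\nabla+2)\big)|W|^2=-\nabla\cdot j+2\operatorname{Im}\bar WS,\tag{3.4}
$$
$$
\big(\tfrac d{d\tau}+b(|\alpha|-\tfrac12)\big)\|\partial^\alpha W\|\le\|[\partial^\alpha,V]W+\partial^\alpha S\| .\tag{3.5}
$$
*The transport in (3.3) damps $\|\cdot\|_{2,p}$ at the rate $b(\frac12-\frac2p)$. The transport in (3.4) damps $\|\cdot\|_{(s)}$ at the rate $bs$. In particular, stationary solutions satisfy, for $p>4$ and $s>0$,*
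$$
b\|W\|_{2,p}\lesssim\|\Delta W\|_{2,p}+\|S\|_{2,p},\qquad b\||W|^2\|_{(s)}\lesssim\|\nabla\cdot j-2\operatorname{Im}\bar WS\|_{(s)} .
$$

**Proof.** Multiply the equation, or its derivative, by the conjugate of the unknown and take imaginary parts. The rates follow by scaling. In the stationary case, integrate along rays from the origin. ∎

**Lemma 3.3** (cf. [10]). *Let $H=-\frac12\Delta+E-Fz$ with $E>0$ and $0<F<1$. For $\sigma>1/4$, the operator $\langle z\rangle^{-\sigma}(H-i0)^{-1}\langle z\rangle^{-\sigma}$ has norm $O(F^{-C})$.*

**Proof.** Take the Fourier transform in $X$ and rescale $z$. The Airy Green function is bounded by $\langle z-\lambda\rangle^{-1/4}\langle z'-\lambda\rangle^{-1/4}$. The weighted kernel is therefore Hilbert–Schmidt, uniformly in $\lambda$. ∎

## 4. The soliton in its own decelerating field

In Sections 4 to 6 all functions are invariant under rotations of $X$, and
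$$
\mu=\Lambda^{-1/2}e^{-\Lambda},\qquad \mathcal K\rho=-\Lambda^{-1}K*\rho,\qquad F_0=6\zeta(3)/\pi^2 .
$$
We fix a small $\theta>0$ and then take $\Lambda$ large.

Let $\tilde z\le z$ be a smooth nondecreasing truncation of $z$, with $\tilde z=z$ for $F_0z\le(\frac12-2\theta)\Lambda$ and $F_0\tilde z\le(\frac12-\theta)\Lambda$ everywhere. Let $\omega=e^{d(z)}$, where $d=0$ for $z\le C_\theta$ and
$$
0\le d'\le(1-\theta-2F_0\tilde z/\Lambda)^{1/2},\quad\text{with equality for } z\ge C_\theta+1 .
$$
Here $C_\theta$ is a large constant.

**Proposition 4.1.** *There exist $\varphi>0$, $E=\frac12+o(1)$ and $F=(F_0+o(1))/\Lambda$ such that*
$$
H_c\varphi:=(-\tfrac12\Delta+E-F\tilde z+V_c)\varphi=0,\qquad V_c=\mathcal K\varphi^2,
$$
*with the following properties.*

*(1) One has $\|\varphi\|^2\to2$ and $\|\omega e^{|y|/\Lambda^2}\partial^\alpha\varphi\|\le\Lambda^{C_\alpha}$. Moreover,*
$$
V_c=-\big(1-\Lambda^{-1}\log\langle X\rangle\big)_+\operatorname{sech}^2z+o(1)\quad\text{uniformly},\tag{4.1}
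$$
$$
|\nabla_\mu V_c|\lesssim\Lambda^{-1}|X|^{-1}\langle z_-\rangle^{1/2}\omega^{-1}\quad\text{for }|X|\ge\Lambda^4 .\tag{4.2}
$$

*(2) Let $\mathcal Iu=H_cu+2\varphi\,\mathcal K(\varphi\operatorname{Re}u)$ and $e=(\varphi,\tilde z\varphi,i\varphi)$. The problem*
$$
\mathcal Iu=S+\nu\cdot e,\qquad \operatorname{Re}\langle u,e\rangle=0,\qquad \nu\in\mathbb R^3,
$$
*is uniquely solvable. For $\varpi=(\omega\langle X\rangle^\alpha\langle z\rangle^\beta)^{\pm1}$ with $\alpha,\beta\ge0$,*
$$
\|\varpi u\|_{H^1}+|\nu|\le\Lambda^C\|\varpi S\| .\tag{4.3}
$$

**Proof.** Put $\delta=1/\Lambda$, $X=\Lambda^{1/2}\xi$ and $\varphi=\Lambda^{-1/2}\Phi(z,\xi)$. The equation becomes
$$
-\tfrac12\partial_z^2\Phi-\tfrac\delta2\Delta_\xi\Phi+(E-F\tilde z)\Phi+\mathcal K'(\Phi^2)\Phi=0 .
$$
For Schwartz $\sigma$, with $\sigma_1=\int\sigma\,d\xi$ and $\ell=\min(\log\langle\xi\rangle,\Lambda)$, Lemma 3.1(2) gives
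$$
\mathcal K'\sigma=-\sigma_1+\delta(\log*_\xi\sigma-\mathcal B\sigma_1)+O(e^{-\Lambda/2}\langle\xi\rangle^{1/2})=-(1-\delta\ell)\sigma_1+O(\delta).\tag{4.4}
$$

*Step 1: the transverse problem.* By [17], the functional
$$
\tfrac12\int|\nabla\psi|^2+\tfrac13\iint\log|\xi-\xi'|\,\psi(\xi)^2\psi(\xi')^2
$$
has a positive radial minimizer $\psi$ with $\|\psi\|=1$, decaying faster than any exponential. It is the ground state, with eigenvalue $0$, of
$$
h=-\tfrac12\Delta+\tfrac23\log*\psi^2-\lambda .
$$
The Hessian $h+\frac43\psi\log*(\psi\,\cdot)$ is nonnegative on the radial functions orthogonal to $\psi$.

It is in fact strictly positive there (compare [3]). A null vector $p$ satisfies $hp+Y\psi=0$ with $\Delta Y=\frac{8\pi}3\psi p$. By scaling, $p_0=2\psi+\xi\cdot\nabla\psi$ solves the same system. Subtract a multiple of $p_0$ so that $p(0)=0$, and suppose $Y(0)>0$. The identity
$$
\big(r\psi^2(p/\psi)'\big)'=2rY\psi^2
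$$
then shows that $p/\psi$, $Y$ and $r\psi^2(p/\psi)'$ all increase, which contradicts the decay of $p$. The same holds with opposite signs, so $Y(0)=0$ and the original $p$ is a multiple of $p_0$. Since $\langle p_0,\psi\rangle=1$, that multiple is zero.

*Step 2: an approximate solution.* Let $a=\operatorname{sech}z$. At $E=\frac12$ and $F=F_0\delta$, the function $a\psi$ has error $\delta G$ up to exponentially small terms, where
$$
G=-\tfrac12a\Delta\psi+(a^2\log*\psi^2-\mathcal Ba^2-F_0z)\,a\psi .
$$
The linearized operator $\mathcal I_0$ at $\delta=0$ acts as
$$
L_+=-\tfrac12\partial_z^2+\tfrac12-3a^2\ \text{ on } L^2_z\otimes\psi,\qquad L_-=-\tfrac12\partial_z^2+\tfrac12-a^2\ \text{ on } L^2_z\otimes\psi^\perp .
$$
Its kernel is spanned by $a'\psi$ and $a\otimes\psi^\perp$.

The function $G$ is orthogonal to $a\otimes\psi^\perp$ because $h\psi=0$. Also
$$
\langle G,a'\psi\rangle=F_0-\tfrac12\int(a^2)'\,\mathcal Ba^2\,dz=F_0-\frac14\int_0^\infty\frac{\pi^2k^3\,dk}{\sinh^2(\pi k/2)}=0 .
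$$
Hence $\Phi_1=-\mathcal I_0^{-1}G$ is smooth and exponentially decreasing, and $\Phi_a=a\psi+\delta\Phi_1$ has error $O(\delta^2)$ in $L^2$.

*Step 3: coercivity.* We now allow $|E-\frac12|,\ |F-F_0\delta|\le\delta^{5/4}$. Write $u=u_s+ap(\xi)$, where $ap$ is the orthogonal projection of $u$ onto $a\otimes\psi^\perp$, and set
$$
\|u\|_*^2=\|u_s\|^2_{L^2_\xi H^1_z}+\delta\|u\|^2_{H^1}+\delta\|z_-^{1/2}u\|^2 .
$$
Let $Q_+$ and $Q_-$ be the quadratic forms of the linearization at $\Phi_a$ in the real and imaginary directions. We claim that
$$
Q_\pm(u)\ge c_0\|u\|_*^2-C\langle u,a\psi\rangle^2-C\langle u,za\psi\rangle^2,\tag{4.5}
$$
the last term being absent for $Q_-$.

By (4.4), the local potential is $-a^2+\delta Y$, where $Y=a^2\ell+O(1)$. Locally uniformly in $\xi$,
$$
Y\to a^2\log*\psi^2-\mathcal Ba^2-2a\langle\Phi_1,\psi\rangle_\xi .
$$
We lower $Y$ to the bounded function $Y-a^2(\ell-M)_+$, with $M$ large and fixed. Since $\|p\|\lesssim\delta^{-1/2}\|u\|_*$, all terms mixing $u_s$ and $ap$ are then $o(\|u\|_*^2)$. So are the contributions of the offsets of $E$ and $F$.

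On $u_s$ we obtain the forms of $L_\pm-F\tilde z$. It is known [19] that $L_+$ is coercive on $\{a,za\}^\perp$ and $L_-$ on $a^\perp$. A localization in $z$ shows that this survives the term $-F\tilde z$, because that term is $o(1)$ on bounded sets and $\frac12-F\tilde z\ge\theta/2$.

On $ap$ we obtain $2\delta$ times the Hessian of Step 1 for $Q_+$, and $2\delta h$ for $Q_-$, with the logarithm truncated at height $M$. The constant $\lambda$ is identified by testing $\mathcal I_0\Phi_1+G=0$ against $a\psi$. For large $M$ these forms are coercive in $H^1$ on $\psi^\perp$, by Step 1 and compactness. This proves (4.5).

*Step 4: existence.* We have $\|\int\Phi_au\,d\xi\|_{L^1\cap L^2}\lesssim\|u\|_*$. The multiplier bound of Lemma 3.1(2) therefore gives, for $\mathcal K'$ and for its adjoint,
$$
\|\mathcal K'(\Phi_au)\|_{L^\infty_\xi L^2_z}\lesssim\|u\|_*,\qquad \|\mathcal K'(u_1u_2)\|_{L^\infty_\xi L^2_z\cap L^\infty}\lesssim\|u_1\|_{H^1}\|u_2\|_{H^1}.
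$$
Put $\Phi=\Phi_a+\Psi$. In the norm dual to $\|\cdot\|_*$, the quadratic terms are $O(\delta^{-1}\|\Psi\|_*^2)$, the cubic terms are $O(\delta^{-2}\|\Psi\|_*^3)$, and the error of Step 2 is $O(\delta^{3/2})$.

By (4.5), the Lax–Milgram lemma and contraction, there is a real $\Psi\perp a\psi,\,za\psi$ with $\|\Psi\|_*\lesssim\delta^{3/2}$ that solves the equation up to a term $\nu_0a\psi+\nu_1za\psi$. Testing against these two functions gives
$$
(\nu_0,\nu_1)=(E-\tfrac12,\ F_0\delta-F)+O(\delta^{3/2}).
$$
Brouwer's theorem yields $E,F$ with $\nu_0=\nu_1=0$.

The same bounds give (4.1). They also show that (4.5) holds at $\Phi$, with the constraints $e$. This proves (2) without weights. It also shows that $H_c\ge c_0\delta$ on $\varphi^\perp$, so $\varphi$ is the ground state of $H_c$ and is positive.

*Step 5: weights.* Let $\chi_0$ be the indicator function of $\{|z|\le C_\theta,\ |X|\le\Lambda\}$. Then $H_c+\chi_0\ge c_0\delta$. Conjugation by a weight with logarithmic gradient $O(\Lambda^{-2})$ preserves this bound. For $|z|\ge C_\theta$ we also have
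$$
E-F\tilde z+V_c-\tfrac12d'^2\ge\theta/5 .
$$
Agmon's identity
$$
\operatorname{Re}\langle-\Delta u,\zeta^2u\rangle=\|\nabla(\zeta u)\|^2-\|u\nabla\zeta\|^2
$$
therefore bounds $(H_c+\chi_0)^{-1}$ by $\Lambda^C$ in the weights $\omega e^{|y|/\Lambda^2}$ and $\omega\langle X\rangle^\alpha\langle z\rangle^\beta$.

This gives the decay of $\varphi$. It gives (4.3) for growing weights, by treating $\chi_0u$ and the nonlocal term as sources. Decaying weights follow by duality.

Finally, the same identity in the variable $z$ alone gives $\|\omega e^{c_0|z|}\partial_z^l\varphi\|\le C$ for $l\le2$. With the gradient bound of Lemma 3.1(2), this yields (4.2). ∎

We next compute the tunnelling rate. Let
$$
H=-\tfrac12\Delta+E-Fz,\qquad h_*=F(z-\tilde z)\varphi,\qquad \Gamma=\operatorname{Im}\langle(H-i0)^{-1}h_*,h_*\rangle .
$$

**Lemma 4.2.** *One has $\log\Gamma=-\big(\frac{2}{3F_0}+O(\theta)\big)\Lambda$.*

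**Proof.** On the support of $h_*$ we have $d\ge(1-C\theta)/(3F)$. Lemma 3.3 then gives the upper bound.

For the lower bound, write $\Gamma=CF^{-1/3}\int|\langle h_*,\Psi_k\rangle|^2dk$, where
$$
\Psi_k=e^{ik\cdot X}\operatorname{Ai}\Big((2F)^{1/3}\Big(\frac{E+k^2/2}F-z\Big)\Big).
$$
Since $H\Psi_k=0$ and $(H+V_c)\varphi=-h_*$, we have $\langle h_*,\Psi_k\rangle=\langle-V_c\varphi,\Psi_k\rangle$. Note that $-V_c\varphi\ge0$.

Take $|k|\le\Lambda^{-5}$. Then $\operatorname{Re}\Psi_k>0$ on $\{z<E/F,\ |X|\le\Lambda^4\}$, and the part $|z|\le1$ of this set contributes at least $e^{-1/(3F)-o(\Lambda)}$. Since $|V_c\varphi|\le\Lambda^C\omega^{-3}e^{-c_0|y|/\Lambda^2}$, the complement contributes $O(e^{-(1-C\theta)/F})$. ∎

## 5. Approximate self-similar profiles

Let $b_0=2\Gamma/\|\varphi\|^2$. We work with parameters
$$
\mathbf p=(E',F',b),\qquad |E'|,|F'|\le b_0^{3/4},\qquad b_0/2\le b\le2b_0 .
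$$
Since $3F_0/2=9\zeta(3)/\pi^2=1.096\ldots$, Lemma 4.2 gives
$$
b^{1.1}\le\mu\le b^{1.09}.\tag{5.1}
$$
Put
$$
\mathcal L=-\tfrac12\Delta-ib(y\cdot\nabla+1)+E+E'-(F+F')z,\qquad v_*=(F+F')/b .
$$
On $W=e^{-iv_*z}U$, and in the variable $\tilde y=y+(v_*/b)e_z$, the operator $\mathcal L$ acts as
$$
-\tfrac12\Delta-ib(\tilde y\cdot\nabla+1)+\tfrac12v_*^2+E+E' .\tag{5.2}
$$
Lemma 3.2 therefore applies. We write $\tilde\nabla=\nabla-iv_*e_z$ and $\tilde\nabla_\mu=(\mu\tilde\nabla_z,\nabla_X)$.

The notation $A\lessapprox A'$ means $A\le b^{-C\theta}A'$ for large $\Lambda$. Here $C$ may depend on all the fixed parameters except $\theta$, which is chosen last. We use the weights
$$
n=\langle b^2y\rangle,\qquad w=(\langle y\rangle n)^{1/2}.
$$

We need three classes of functions. A function $h$ is *tame of size $\beta$* if
$$
\|y^\alpha\partial^{\alpha'}h\|_\infty\le C_{\alpha\alpha'}\,\beta\,b^{-C\theta(1+|\alpha|+|\alpha'|)}\quad\text{for all }\alpha,\alpha' .
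$$
Let $T_1=N_1\Lambda/b$ with $N_1$ fixed, and put $w_T=b^{-1}\sinh bT$ and $q_T=e^{bT}/\langle w_T\rangle$. A *beam* and a *source* of size $\beta$ are functions of the respective forms
$$
h_0+\int_0^{T_1}e^{-iT\mathcal L}h(T)\,dT,\qquad h_0+\int_0^{T_1}q_T\,e^{-iT\mathcal L}h(T)\,dT,
$$
with $h_0$ and $h(T)$ uniformly tame of size $\beta$.

We work modulo *negligible* functions, whose Schwartz seminorms are all $O(b^\infty)$. In particular we cut $\varphi$ and $e$ off to $|y|\le b^{-\theta}$.

**Lemma 5.1.** *Let $f_1,f_2,f_3$ be beams of sizes $\beta_1,\beta_2,\beta_3$. The following hold modulo negligible terms.*

*(1) The beam $f_1$ is supported in $\{|X|+z_-\lessapprox w,\ |y|\le b^{-C(N_1)}\}$, and*
$$
|f_1|+n|\tilde\nabla_\mu f_1|\lessapprox\beta_1n^{1/2}w^{-3/2},\qquad |\partial^\alpha(f_1\bar f_2)|\lesssim b^{-C\theta(1+|\alpha|)}\beta_1\beta_2\,n\,w^{-3-|\alpha|}.
$$

*(2) The function $f_3\,\mathcal K(f_1\bar f_2)$ is a source of size $\beta_1\beta_2\beta_3$.*

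*(3) For every source $S$ of size $\beta$ there is a beam $f$ of size $\beta$ with $\mathcal Lf=S+e^{-iT_1\mathcal L}h$, where $h$ is tame of size $\beta$.*

**Proof.** For $T\ge1$, Mehler's formula reads
$$
e^{-iT\mathcal L}h=w_T^{-3/2}e^{bT/2}e^{i\Theta_T(y)}(\mathcal M_Th)(\eta),\qquad \eta=\frac{y-y_T}{w_T}.\tag{5.3}
$$
Here $y_T=(v_*/b)(\cosh bT-1)e_z$. Up to a constant, $\mathcal M_Th$ is the Fourier transform of $e^{i(b\coth bT+b)|y|^2/2}h$. The phase satisfies
$$
\nabla\Theta_T=v_*e_z+e^{-bT}(\eta-v_*e_z),\qquad \partial_T\nabla\Theta_T=-\eta/w_T .
$$

The maps $\mathcal M_T^{\pm1}$ preserve tameness, so we may cut off to $|\eta|\lessapprox1$. The times $T\lessapprox1$ contribute a tame function. For later times, $w_T$ and $e^{bT}$ are comparable to $w$ and $n$ on the packet, up to powers of $\Lambda$. The centre $y_T$ moves at speed $(F+F')w_T$, so two packets overlap only if $|T-T'|\lessapprox1$. In that case $|\nabla(\Theta_T-\Theta_{T'})|\lessapprox1/w$. This proves (1).

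For (2), we use
$$
K*\big(\langle X\rangle^{-2}1_{\{|y|\le b^{-C}\}}\big)\lessapprox1,\tag{5.4}
$$
which follows by integrating in $z$ first. Only sources with $z'\ge z$ contribute to $\mathcal K$. On the support of a beam, (1) and (5.4) therefore give
$$
|\partial^\alpha\mathcal K(f_1\bar f_2)|\lesssim b^{-C\theta(1+|\alpha|)}\beta_1\beta_2\,n\,w^{-1-|\alpha|}.
$$
As a function of $\eta$, this is a tame multiplier of size $\beta_1\beta_2q_T$.

For (3), take $f=\int_0^{T_1}e^{-iT\mathcal L}k(T)\,dT$ with $k(T)=ih_0+i\int_0^Tq_{T'}h(T')\,dT'$. Integrate by parts, and note that $\int_0^{T_1}q_T\,dT\lessapprox1$. ∎

**Proposition 5.1.** *Let $N_0$ and $s'>0$ be given. For large $N_1$ and small $\theta$, there exist a beam $f$ of size $b^{1/2}$ and $\nu^0\in\mathbb R^3$, both continuous in $\mathbf p$, such that $U=\varphi+f$ satisfies*
$$
(\mathcal L+V_U)U=\nu^0\cdot e+r,\qquad V_U=\mathcal K|U|^2 .
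$$
*For $|\alpha|\le8$ and an absolute constant $C$,*
$$
|\tilde\nabla^\alpha U|\le b^{-C}\langle y\rangle^{-1-|\alpha|},\qquad |\tilde\nabla^\alpha r|\le b^{2N_0}\langle y\rangle^{-1+s'-|\alpha|}.\tag{5.5}
$$
*Moreover,*
$$
\nu^0=\big(E'+O(b^{0.9}),\ -F'+O(b^{0.9}),\ \tfrac12(b-b_0)+O(b^{1.2})\big).\tag{5.6}
$$

**Proof.** Call $S$ a *core source* of size $\beta$ if $\omega S$ is tame of that size. We have
$$
(\mathcal L+V_c)\varphi=E'\varphi-F'\tilde z\varphi-h_*+\text{(a core source and a source, both of size }b).
$$
The function $h_*$ is tame of size $b^{1/2}$. Let
$$
f_0=i\int_0^{T_1}e^{-iT\mathcal L}h_*\,dT .
$$
Then $\omega^{-1}(-\frac12\Delta+E-F\tilde z)f_0$ is tame of size $b$, because $\omega^{-1}\lessapprox b^{1/2}$ where $z\ne\tilde z$. By Agmon's identity, $\omega^{-1}f_0$ is tame of size $b$. The error of $\varphi+f_0$ therefore consists of the terms $E'\varphi-F'\tilde z\varphi$, a core source and a source of size $b$, and an end term $e^{-iT_1\mathcal L}h$.

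We now alternate two corrections.

(a) We remove a source of size $\beta$ by Lemma 5.1(3). The resulting beam $f'$ creates the core source $V_cf'+2\varphi\mathcal K(\varphi\operatorname{Re}f')$, of size $\beta$. By Lemma 5.1(2), all other new terms are sources of size $b^{1/2}\beta$ or end terms.

(b) We remove a core source of size $\beta$ by Proposition 4.1(2), changing $\nu^0$ by $\lessapprox\beta$. By (4.3) and elliptic regularity, the correction $u$ is such that $\omega u$ is tame of size $\beta$. All new terms, in particular $F(z-\tilde z)u$, are sources of size $b^{1/2}\beta$.

Each cycle gains a factor $b^{1/2}$, and we stop after finitely many. By (5.3), a beam or an end term of size $\beta$ obeys the first bound in (5.5) with an extra factor $\beta$. The end terms are supported in $|y|\ge e^{N_1\Lambda}$. This proves (5.5) for large $N_1$. It also proves the first two components of (5.6), and shows that $f-f_0$ has size $b$.

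For the last component, let $\chi$ be a cutoff at a radius $b^{-C\theta}$, so large that $\varphi$ and $h_*$ are negligible where $\chi\neq1$. Take the imaginary part of the scalar product of the equation with $\chi U$. This gives
$$
\nu^0_3\|\varphi\|^2=\tfrac b2\|\varphi\|^2+\tfrac12\int\nabla\chi\cdot\operatorname{Im}\bar U\nabla U+O(b^{1.2}).
$$
Let $f_+=(H-i0)^{-1}h_*$. On the support of $\chi$, only the times $T\lessapprox1$ contribute to $f_0$ and $f_+$. Duhamel's formula then gives $|f-f_+|+|\nabla(f-f_+)|\lessapprox b$ there. Up to $O(b^{1.2})$, the flux term is therefore
$$
\operatorname{Im}\langle Hf_+,\chi f_+\rangle=-\Gamma=-\tfrac12b_0\|\varphi\|^2 .\qquad∎
$$

## 6. Existence of a self-similar profile

We correct $U$ into an exact solution $U+g$. The parameters are chosen in the following order: $\gamma>0$ small, $s'=\gamma/64$, $N_0$ large, $N_1$ large, $\theta$ small, and $\Lambda$ large. Let
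$$
\varpi=\omega^{-1}\langle X\rangle^{-1/2}\langle z\rangle^{-1},\qquad \mathcal K_1\sigma=\mathcal K\sigma-\mathcal K(1_{\{z>b^{-2}\}}\sigma)(0).
$$
We decompose $V_U=V_c+V_m+V_f$, with $V_m=2\mathcal K(\varphi\operatorname{Re}f)$ and $V_f=\mathcal K|f|^2$.

**Lemma 6.1.**

*(1) Let $L=\|w^{-1/2}n^{-\gamma}g\|$ and $L'=\|w^{-1/2}n^{1/2}\tilde\nabla_\mu g\|$. For beams $f_1,f_2$ of sizes $\beta_1,\beta_2$,*
$$
\|n^{-1/2-\gamma}f_1\mathcal K_1(\bar f_2g)\|\lessapprox\beta_1\beta_2L,\qquad \|\tilde\nabla_\mu(f_1\mathcal K_1\operatorname{Re}(\bar f_2g))\|\lessapprox\beta_1\beta_2(L+L').
$$

*(2) Everywhere, $|V_m|\lessapprox b^{1/2}$, $|V_f|\lessapprox b$ and $|\nabla_\mu V_f|\lessapprox bw^{-1/2}$. Furthermore:*

- *For $\mu|X|\le1$: $\ |V_c|\lessapprox\omega^{-2}\langle z\rangle^{-1}$, $\ |\nabla_\mu V_c|\lessapprox\varpi^2$ and $|\nabla_\mu V_m|\lessapprox b^{1/2}\varpi w^{-1/2}$.*
- *For $|X|\ge b^{-1/2}$: the bound (4.2) holds for $V_c+V_m$.*
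- *For $|z|\ge b^{-1/2}$ or $|X|\ge b^{-2}$: $\ |\nabla_\mu(V_c+V_m)|\lessapprox b^{5/4}n^{-1/2}$.*

**Proof.** (1) Let $q=n/w$. By (5.4), we have $K*(|f_2|^2/q)\lessapprox\beta_2^2$, and the reflected kernel applied to $|f_1|^2$ is $\lessapprox\beta_1^2$. The Schwarz inequality then gives
$$
\|f_1\mathcal K(\bar f_2g)\|\lessapprox\beta_1\beta_2\|q^{1/2}g\|.\tag{6.1}
$$

Decompose the output into dyadic shells in $n$ and the input into dyadic shells in $n'$. The number of shells is $\lessapprox1$. A beam of size one has $L^2$ norm $\lessapprox(n/b)^{1/2}$ on a shell.

For $n\gtrsim n'$ we use (6.1). The subtracted constant contributes an operator of norm $\lessapprox b(n/n')^{1/2}$. For $n\ll n'$, the kernel of $\mathcal K_1$ is $O(|y||y'|^{-2})$ on the supports, which gives norm $\lessapprox b(n/n')^{3/2}$. This proves the first bound.

The second bound follows from the first, from (6.1), and from the estimate of $\tilde\nabla_\mu f_i$ in Lemma 5.1(1).

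(2) The functions $\omega^2\varphi^2$ and $\omega\varphi f$ are tame, of sizes $1$ and $b^{1/2}$. Decompose them into unit cells and apply Lemma 3.1(3) and (5.1). This gives the statements on $V_c$ and $V_m$.

The bound on $V_f$ is (5.4). For its gradient, decompose $|f|^2$ into cells of size $w_0$ along the axis, with $w_0$ dyadic, and apply Lemma 3.1(3) after rescaling. The factor $\langle z+\mu|X|\rangle^{-1}$ is summable over the cells, up to a logarithm. The cells of size $w_0$ therefore contribute $\lessapprox b/w_0$ where $w\lesssim w_0$, and $\lessapprox b|y|^{-1/2}$ elsewhere. Both are $\lessapprox bw^{-1/2}$. ∎

Let $\chi_R=\chi(y/R)$, with $R$ arbitrarily large. We look for $(g,\nu)$ such that
$$
(\mathcal L+\chi_RV_U)g+Z\,(U+\chi_Rg)=\nu\cdot e-r,\qquad \operatorname{Re}\langle g,e\rangle=0,\tag{6.2}
$$
where
$$
Z=\mathcal K_1(2\operatorname{Re}\bar Ug)+Z_2,\qquad Z_2=\mathcal K(\chi_R|g|^2)-\mathcal K(\chi_R|g|^2)(0).
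$$
The unknown $g$ lies in the space where $e^{-iv_*z}g\in\dot H^1\cap\dot H^4$. We set
$$
\epsilon=\sum_{l=1}^4\|\tilde\nabla^lg\|+|\nu| .
$$

We deform (6.2) in two stages. First we replace $Z$ by $Z^\flat+\lambda(Z-Z^\flat)$, where $Z^\flat=2\mathcal K(\varphi\operatorname{Re}g)$, and let $\lambda$ go from $1$ to $0$. Then we multiply $Z^\flat\chi_Rg$ and $r$ by a factor going from $1$ to $0$. The final equation is linear and homogeneous.

**Lemma 6.2.** *For large $R$, no solution of any of these equations has $\epsilon=b^{N_0}$.*

**Proof.** Suppose there is one. We write $A\preceq A'$ for $A\lesssim b^{-C}A'$, where $C$ is an *absolute* constant. In Lemma 3.2, derivatives of $g$ are understood as $\tilde\nabla$.

*Step 1: rough bounds.* Let $s=\gamma/2$ and
$$
\epsilon_0=\sum_{l=1}^3\|\tilde\nabla^lg\|+|\nu|+\epsilon^2 .
$$
In the first stage, $U+g$ solves an equation with a real potential and source $(\nu^0+\nu)\cdot e$. Hence (3.3) gives $\|g\|_{2,p}\preceq1$ for $p>4$.

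Let $\rho'=|U+g|^2-|U|^2$. Subtract the identities (3.4) for $U+g$ and for $U$. By (3.1), (5.5) and Hardy's inequality,
$$
\|\rho'\|_{(s/16)}\preceq\epsilon_0 .
$$
Therefore $|Z|\preceq\epsilon_0\langle y\rangle^{s/16}$. In the second stage this last bound is immediate.

Applying (3.3) to $g$ now gives $\|g\|_{2,p}\preceq\epsilon_0$ whenever $\frac12-\frac2p\ge\frac s8$. On a shell $|y|\sim R'$ it follows that
$$
\|\bar Ug\|_{(0)}\preceq R'^{\,s/8}\epsilon_0,\qquad \|\nabla(\bar Ug)\|_{(0)}\preceq R'^{-1/2}\epsilon_0 .
$$
Interpolating and summing over the shells gives $\|\bar Ug\|_{(s/2)}\preceq\epsilon_0$. In the first stage we deduce $\||g|^2\|_{(s/2)}\preceq\epsilon$. Since also $\|\nabla|g|^2\|_{(0)}\preceq\epsilon^2$, interpolation and Lemma 3.1(1) yield
$$
\|\langle y\rangle^{-s}Z_2\|_\infty+\|\nabla Z_2\|_{\infty,3}\preceq\epsilon_1:=\epsilon^{1+s/2}.
$$

Next apply (3.5) with $|\alpha|=4$. The kernel $K$ gains one derivative, so $\epsilon\preceq\epsilon_0$. By interpolation,
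$$
\epsilon\preceq\|\tilde\nabla g\|+|\nu| .\tag{6.3}
$$

In what follows, the terms $Z_2U$, $Z\chi_Rg$ and $r$ contribute errors $\preceq\epsilon_1$. The potential $Z\chi_R$ is real, so it enters the global estimates only through its gradient. We omit these errors until the end of the proof.

*Step 2: local bounds.* Let $\chi_1=1$ on $\{|z|\le2b^{-1/2},\ |X|\le2b^{-0.9}\}$, with support in the doubled box. Put
$$
N=\|\tilde\nabla_\mu g\|,\qquad M=\|n^{-1/2-\gamma}g\|,\qquad G=\|\varpi\chi_1g\|_{H^1}+|\nu| .
$$
The linear source terms are $\nu\cdot e$ and the four terms $f_1\mathcal K_1\operatorname{Re}(\bar f_2g)$ with $f_1,f_2\in\{\varphi,f\}$. We estimate them by Lemma 6.1(1). Since $\varpi^{-1}\varphi$ is tame, we may replace $L$ and $L'$ by $G$ when $f_2=\varphi$. We may insert the weight $\varpi^{-1}$ on the left when $f_1=\varphi$.

(a) *The weighted mass.* Let $W=e^{-iv_*z}g$ and use the form (5.2). Test the equation against $\chi(b^2y)^2W$ and take real parts. The constant $v_*^2/2$ dominates, and the norm of $g$ on $\{n\le C\}$ is $\lessapprox b\|\nabla W\|$, plus source terms.

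Next test against $\langle b^2\tilde y\rangle^{-1-2\gamma}W$ and take imaginary parts. For $n\ge C$ the dilation term has the favourable sign, with a rate $\gtrsim\gamma b$. The flux term is $O(b^2M\|\nabla W\|)$. Since $b\|\nabla W\|\le b^{-0.1}N$ by (5.1), we obtain
$$
M\lessapprox b^{-0.1}N+L+b^{-1/2}G .\tag{6.4}
$$

(b) *Local decay.* Caccioppoli's inequality bounds $\|\nabla g\|$ on the support of $\chi_1$ by $b^{-1/4}M$, plus source terms. Apply Lemma 3.3 to $\chi(b^{1/2}y)g$.

The commutator with $\Delta$, the dilation term, the offsets $E',F'$ and the potential $V_m+V_f$ produce a source of norm $\lessapprox b^{1/4}M$. The weight $\langle z\rangle^{1/4+\theta}$ costs a factor $b^{-1/8}$. By Lemma 6.1(2), the term $V_cg$ contributes $\lessapprox b^{-3/8}G$. For $|y|\gtrsim b^{-1/2}$ we have $w^{-1/2}\lesssim b^{1/8}n^{-1/2}$. Hence
$$
L\lessapprox b^{1/8}M+b^{-3/8}G .\tag{6.5}
$$

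(c) *The core.* Apply (4.3), with the weight $\varpi$, to $\chi_1g$. The term $F(z-\tilde z)g$ and the source terms involving $f$ give $\lessapprox b^{1/2}(L+G)$. The term $bX\cdot\nabla_Xg$ gives $b^{0.55}N$. The terms $bz\partial_zg$, the offsets, the potential $V_m+V_f$ and the commutators give $\lessapprox b^{3/4}M+b^{1/2}G+bN$. Hence
$$
G\lessapprox b^{1/2}L+b^{0.55}N+b^{3/4}M .\tag{6.6}
$$

Combining (6.4), (6.5) and (6.6), we obtain
$$
M\lessapprox b^{-0.1}N,\qquad L\lessapprox b^{0.025}N,\qquad G\lessapprox b^{0.525}N .\tag{6.7}
$$
We also have $L'\lessapprox b^{0.005}N$. This is clear on $|y|\ge b^{-0.02}$. On the complement it follows from Caccioppoli's inequality and the bound on $L$.

*Step 3: the neighbourhood of the Mach cone.* Let
$$
\Sigma=\{|z|\le b^{-1/2},\ b^{-0.9}\le|X|\le b^{-2}\}.
$$
Put $\zeta=|X|^{-1}\omega^{-1}\chi_2$, where $\chi_2=1$ on $\Sigma$ and $\chi_2$ is supported in a dyadic enlargement of $\Sigma$. The linear sources vanish there. By (4.1) we have $V_U\ge-1/5$ there, so
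$$
E-F\tilde z+V_U-\tfrac12d'^2\ge c_0(1+Fz_-).
$$

Apply Agmon's identity with the weight $\zeta$. The term $bz\partial_z$ is absorbed, and the term $bX\cdot\nabla_X$ gives $bN\|\zeta g\|$. The remaining derivatives of $\zeta$ and the term $F(z-\tilde z)$ give $\lessapprox b^{2.8}M^2$. Thus
$$
\|(1+Fz_-)^{1/2}\zeta g\|\lesssim bN .
$$
Together with (4.2), this gives
$$
\|g\,\nabla_\mu(V_c+V_m)\|_{L^2(\Sigma)}\lesssim\Lambda^{-1/2}\,bN .\tag{6.8}
$$

*Step 4: conclusion.* Let $S$ be the sum of the linear source terms. The identity behind (3.5) gives
$$
bN^2\lesssim\int|\nabla_\mu(\chi_RV_U)|\,|g|\,|\tilde\nabla_\mu g|+|\langle\tilde\nabla_\mu S,\tilde\nabla_\mu g\rangle| .
$$
By Lemma 6.1(1) and (6.7), the last term is
$$
\lessapprox\big(b(L+L')+b^{1/2}G\big)N+\big(b^{1/2}(L+L')+G\big)G\lessapprox b^{1.005}N^2 .
$$
On $\{n\le b^{-0.01/\gamma}\}$, Lemma 6.1(2) bounds the integral as follows.

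- The potential $V_f$ gives $\lessapprox b^{0.99}LN$.
- On $\{|z|\le b^{-1/2},\ |X|\le b^{-0.9}\}$, the potential $V_c+V_m$ gives $\lessapprox G^2+b^{1/2}LG$.
- On $\Sigma$ it gives $\lesssim\Lambda^{-1/2}bN^2$, by (6.8).
- Elsewhere it gives $\lessapprox b^{1.24}MN$.

By (6.7), all these terms are $o(bN^2)$.

On $\{n\ge n_1\}$, with $n_1=b^{-0.01/\gamma}$, we have $|\nabla V_U|\preceq n_1^{-1/2}$. We also have $\|\nabla V_U\|_{\infty,5/2}\preceq1$. The $L^\infty_zL^3_X$ norm of $\nabla V_U$ on that set is therefore $\preceq n_1^{-1/12}$, and we pair it with $\|g\|_{2,6}\preceq\epsilon$. The term $V_U\nabla\chi_R$ tends to zero in the same norm as $R\to\infty$.

Restoring the omitted errors and using (6.3), we conclude that
$$
\epsilon\preceq\epsilon^{1+\gamma/4}+b^{1/(1200\gamma)}\epsilon .
$$
The exponent hidden in $\preceq$ is absolute. This is a contradiction if $\gamma$ is small and $N_0$ is then large. ∎

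**Proposition 6.1.** *For all sufficiently small $\mu$, equation (2.4) has a solution $W_0\ne0$ with the following properties.*

- *$W_0\in\mathcal X^k_p$ for all $k$ and all $p>4$.*
- *$\langle y\rangle^{1/20}W_0\in\mathcal X^k_p$ for all $k$ and all $p\ge6$.*
- *$\||W_0|^2\|_{(s)}<\infty$ for $0<s\le1$.*
- *$W_0\notin L^2$.*

**Proof.** By (3.5), the operator $\mathcal L^{-1}=i\int_0^\infty e^{-iT\mathcal L}dT$ is bounded on the space of $g$.

It is compact on bounded sets of $H^4$ with fixed compact support. Indeed, with $h_1=(1-\frac12\Delta)^{-1}h$, we have $\mathcal L^{-1}h=h_1+\mathcal L^{-1}h_2$, where $h_2$ involves only $h_1$ and $\nabla h_1$, with polynomial coefficients.

Consider (6.2) together with the equation $\nu^0(\mathbf p)+\nu=0$. This is a compact perturbation of the identity in the unknowns $(e^{-iv_*z}g,\nu,\mathbf p)$. By Lemma 6.2 and (5.6), the deformation has no zero on the boundary of $\{\epsilon\le b^{N_0}\}\times\{\text{parameter box}\}$. At its end the equation for $(g,\nu)$ is linear and injective, and $\nu^0$ has degree $\pm1$. The Leray–Schauder degree is therefore $\pm1$.

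For each large $R$ we thus obtain a function $W=e^{-iv_*z}(U+g)$, which is annihilated by the operator (5.2) with the added potential
$$
V=\chi_R\big(\mathcal K(\chi_R|W|^2)+\text{const}\big).
$$
By Lemma 3.2 and induction on $k$, the norms $\|W\|_{\mathcal X^k_p}$ and $\||W|^2\|_{(s)}$ are bounded uniformly in $R$.

We next obtain uniform decay. Let $m$ be a bounded truncation of $\langle\tilde y\rangle^{1/10}$. Insert $m$ in (3.3) with $p=6$, and in (3.5) for $1\le|\alpha|\le3$. The damping rates remain positive, and the commutators with $\Delta$ are controlled by the unweighted norms. For large $R'$, independent of $R$, this gives
$$
\|mW\|_{\mathcal X^3_6}\le C(R',b)+b^{-C}\sum_{l=1}^3\|1_{\{|y|>R'\}}\nabla^lV\|_{\infty,3}\,\|mW\|_{\mathcal X^3_6}.
$$
The last term can be absorbed. Indeed, the contribution of $V_U$ tends to zero as $R'\to\infty$, and that of $Z$ is $O(b^{N_0-C})$. The stated weighted bounds follow by interpolation.

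These bounds allow us to pass to the limit $R\to\infty$, with convergence of the densities in every norm $\|\cdot\|_{(s)}$. The limit is nonzero because $\|g\|_\infty\le b^{N_0-C}$. A rescaling gives (2.4).

Finally, suppose $W_0\in L^2$. Integrating (3.4) over space would give $\int|W_0|^2=0$. ∎

## 7. Asymptotics for the auxiliary system

From now on $\mu$ and $W_0$ are fixed. We put $\rho_0=|W_0|^2$ and redefine $\mathcal K=-\frac{\mu^2}{2\pi}K*$. We fix
$$
s=1/100,\qquad p=2/s,\qquad 2/r=1-s,
$$
and write $\mathcal X^k=\mathcal X^k_p$. A superscript $\circ$ on $\mathcal K$ means that the potential is normalized to vanish at $y=0$.

Let $\Omega=\{|v-c|\le\eta\}$, where $\eta\ll c_1-1$. Let $\chi(v)$ be supported in $\Omega$ and equal to $1$ for $|v-c|\le\eta/2$.

The auxiliary system is a localized version of (2.2). Choose $t_0=e^{\tau_0}$ large and $W(\tau_0)\in C_c^\infty$. On $[\tau_0-2,\tau_0]$, let $W$ evolve with $V=B=0$. Let $\hat J$ be $\chi$ times the current in (2.2), switched on smoothly during $[\tau_0-2,\tau_0-1]$. Define
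$$
\hat A=\Box^{-1}_{\rm ret}\hat J+\big(\|u(t)\|^2/4\pi|x|,\ 0\big).
$$
For $\tau\ge\tau_0$ we solve
$$
i(\mathcal D+\tfrac12)W=-\tfrac12(\nabla-iB)^2W+VW-i\zeta W,\tag{7.1}
$$
$$
V=\chi\,t\,(\hat A_0-v\cdot\hat A),\qquad B=\Pi_t(\chi\,t^{1/2}\hat A).
$$
Here $\Pi_t$ is a smooth cutoff to frequencies $\lesssim t^{1/2}$ in $y$. The absorbing potential is
$$
\zeta=t^{1/10}\chi_0(\beta),\qquad \beta=t^{1/10}\big(\eta/4-|v-c|\big),
$$
with $\chi_0=1$ for $\beta\le1$ and $\chi_0=0$ for $\beta\ge2$.

Because of $\Pi_t$, no derivative is lost. The system is therefore locally well posed in $H^k$ by the usual iteration, and solutions persist while the norms below remain bounded.

We split $V=V_\rho+V_j+V_Q$, according to the contributions of $\rho$, of $j_B$ and of the Coulomb term. For $l\ge1$ we have $\|\nabla^lV_Q\|_{\infty,r}\lesssim t^{-s/2}$.

We need norms over a time window of length about one. On such a window we regard functions as functions of $\tau'$ and of $t^{1/2}(v-c)$, with $t$ frozen. In these coordinates $\mathcal D=\partial_{\tau'}$. Put
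$$
[\sigma]=\|\sigma\|_{L^1_zL^2_{\tau',X}},\qquad [\![Y]\!]=\|Y\|_{L^\infty_zL^2_{\tau',X}},\qquad \{W\}_q=\|W\|_{L^2_zL^\infty_{\tau'}L^q_X}.
$$
Let $\mathcal R\sigma=t\,\Box^{-1}(t^{-2}\sigma)$, so that $\mathcal D\mathcal R=\mathcal R(\mathcal D+1)$.

**Lemma 7.1.** *Let $\sigma$ be supported in $\Omega$. For both the retarded and the advanced solution,*
$$
[\![\nabla(\chi\mathcal R\sigma)]\!]+t^{-1/2}[\![\chi\mathcal R\sigma]\!]\lesssim[\sigma],
$$
*where the window on the right is lengthened by $1/4$. The corresponding estimates hold after applying $\partial^\alpha$ or $|\nabla_X|^s$.*

**Proof.** The hyperplanes $x_1=v_1t$ with $|v_1-c_1|\le\eta$ are uniformly spacelike. The energy inequality in the wedge between two of them bounds the $L^2$ norm of $\partial\,\Box^{-1}\sigma$ on each by the integral over $v_1$ of the $L^2$ norms of $t\sigma$. Rescaling gives the first bound.

The second bound follows by integrating in $z$, since the solution vanishes on one side of the slab. Spatial derivatives commute with $\Box$. For small $\eta$, a light ray spends a time less than $1/4$ in $\tau$ between two points of $\Omega$. ∎

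We shall take initial data that are bounded in every $\mathcal X^k_q$ independently of $t_0$, with $\|W(\tau_0)\|\le t_0^{1/4}$. Then $\|W\|\le t^{1/4}$ at all later times.

**Lemma 7.2.** *Assume that $\|W\|_{\mathcal X^{10}}+\|\rho\|_{(s/2)}\le C_0$ up to some time, and that $t_0$ is large. Then, up to that time, for all $k$ and all $q>4$,*
$$
\|W\|_{\mathcal X^k_q}+\{\nabla^kW\}_q+\{\nabla^kW\}_\infty\le C_{k,q},\qquad \|\nabla B\|_{L^2_\tau H^k}+\|\nabla V_j\|_{L^2_\tau H^k}\le C_kt^{-1/5}.
$$
*Moreover, $W=O(t^{-\infty})$ in every $H^k(\{\beta\le2\})$.*

**Proof.** Let $M_k$ be the supremum of $\|W\|_{\mathcal X^k}$. We assume provisionally that $\|\nabla B\|_{L^2_\tau H^{10}}+\|\nabla V_j\|_{L^2_\tau H^9}\le1$. This is recovered below with the factor $t^{-1/5}$.

The absorbing term has the favourable sign in Lemma 3.2. Its commutators are small, because $\|\nabla\zeta\|_\infty\|W\|\lesssim t^{-1/20}$.

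*Localization.* Let $m=\langle\beta_+\rangle^{-N}$. We have $\mathcal Dm\le-\frac N{20}m$ for $\beta\ge1$, while $\zeta\ge N$ for $\beta\le1$ and large $t$. Also $|\nabla m|\lesssim t^{-2/5}m$, and by interpolation
$$
\|m\nabla W\|\lesssim t^{1/3}\|mW\|+t^{-(k-1)/3}M_k .
$$
The weighted mass identity, with $N$ large, gives $\|mW\|\lesssim t^{-(k-1)/3}$ whenever $M_k$ is bounded. For $k=10$ this already makes $\zeta W=O(t^{-c_0})$ in $H^7$.

*Maximal norms.* The inequality (3.3) bounds $\|W\|_{2,q}$. Integrating it along the rays bounds $\{W\}_q$. Taking $q$ close to $4$, we get $[\chi\rho]\lesssim t^{1/100}$.

Integrating the derivatives of (3.4) along the rays bounds $[|\nabla_X|^s\rho]$, and bounds $[\nabla^l\rho]$ for $l\ge1$ in terms of $M_{l+2}$. Lemma 7.1 converts these into bounds on $V_\rho$.

Now apply (3.3) to $\nabla^lW$, inductively in $l$. This bounds $\{\nabla^lW\}_q$ and $\{\nabla^lW\}_\infty$ in terms of $M_{\max(l+4,10)}$.

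*Potentials.* In each product, put the factor with fewer derivatives in a maximal norm. For $k\ge11$, Lemma 7.1 then bounds $[\![\nabla^lV_\rho]\!]$, for $2\le l\le k$, in terms of $M_{k-1}$.

Applying Lemma 7.1 also to $(\mathcal D+1)\rho$, and using the Sobolev inequality in $\tau'$, we bound $\|\nabla^lV_\rho\|_\infty$ for $1\le l\le4$ in the same terms.

The potentials $B$ and $V_j$ carry a factor $t^{-1/2}$. Passing from $[\![\cdot]\!]$ to $L^2_{\tau,y}$ costs $t^{1/4}$. The part of $B$ generated by $j_B$ carries another factor $t^{-1/2}$, which pays for one derivative thanks to $\Pi_t$. Hence, for $k\ge10$,
$$
\|\nabla B\|_{L^2_\tau H^k}+\|\nabla V_j\|_{L^2_\tau H^{k-1}}\le t^{-1/5}C(M_{k-1})(1+M_k).
$$

*Energy.* We use (3.5) at order $k\ge11$, in which the top order magnetic terms cancel. We estimate $\nabla^lV_\rho\,\nabla^{k-l}W$ by $[\![\nabla^lV_\rho]\!]\{\nabla^{k-l}W\}_\infty$ when $l\ge5$, and by $\|\nabla^lV_\rho\|_\infty M_{k-1}$ when $l\le4$. The resulting source is at most $C(M_{k-1})(1+t^{-1/5}M_k)$ in $L^2_\tau L^2$. Gronwall's inequality and induction on $k$ complete the proof. ∎

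Let $P$ be a smooth cutoff to frequencies $\lesssim1$, and let $\tilde P=\frac12[y\cdot\nabla,P]$. Multiply $W$ by a function of $\tau$ of modulus one, chosen so that $V-V_0$ vanishes at $y=0$. We measure the distance to the profile by
$$
\mathbf x=(q,\sigma)=\big(W-W_0,\ P(\rho-\rho_0)\big),\qquad \|\mathbf x\|=\|q\|_{\mathcal X^4}+\|\sigma\|_{(s/2)} .
$$
For potentials we use the norm $\|Y\|_{\mathcal Y}=\sum_{l=1}^6\|\nabla^lY\|_{\infty,r}$.

**Lemma 7.3.** *Under the assumptions of Lemma 7.2, suppose that $\|\mathbf x\|\le\epsilon$ on a lengthened window, at all times after $\tau_0$. Then*
$$
\|V-\mathcal K^\circ\rho\|_{L^2_\tau\mathcal Y}\le C\epsilon^{1+c_0}+C't^{-c_0}.
$$
*Only $C'$ depends on the support of $W(\tau_0)$.*

**Proof.** The terms $V_j$ and $V_Q$ have already been estimated. All higher derivatives are bounded, so by interpolation it suffices to estimate $\|\nabla(V_\rho-\mathcal K^\circ\rho)\|_{\infty,r}$. Split $\rho$ by a cutoff at $|y|\sim t^\kappa$, with $\kappa$ small. We take the cutoff constant along the rays in the window.

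*The near part.* Its derivatives are bounded, and they are Hölder continuous of order $1/2$ in $\tau$ with constant $t^{C\kappa}$. By (2.3), the gradients of the two potentials differ by $O(t^{C\kappa-1/8})$ for $|y|\le t^{1/4}$. For $|y|\ge t^{1/4}$, each is $O(t^{C\kappa}|y|^{-1/2})$. Both are bounded in $L^\infty_zL^{r'}_X$, where $2/r'=1-s/2$. Interpolation gives a difference $O(t^{-c_0})$.

*The far part.* We estimate the two potentials separately. The far part of $\rho-\rho_0$ is $O(\epsilon)$ in $\|\cdot\|_{(s/2)}$. By the decay of $W_0$, its gradient is $O(\epsilon^2+t^{-c_0})$ in $\|\cdot\|_{(0)}$. The far part of $\rho_0$ is treated in the same way. Hence
$$
\|\rho_{\rm far}\|_{(s)}\lesssim\epsilon^{1+c_0}+t^{-c_0}.
$$

Up to $O(t^{-c_0})$, we have $(\mathcal D+1)\rho=-\operatorname{Im}\bar W\Delta W$. In the far region, $\{W\}_\infty+\|\Delta W\|\lesssim\epsilon+t^{-c_0}$ by (3.3). Therefore
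$$
[|\nabla_X|^s(\mathcal D+1)\rho_{\rm far}]\lesssim\epsilon^{1+c_0}+t^{-c_0}.
$$
For times before $\tau_0$, the far part is $O(t^{-\infty})$. We conclude by Lemma 3.1(1), Lemma 7.1 and the Sobolev inequality in $\tau'$. ∎

The linearized limiting system is
$$
\begin{cases}
i(\mathcal D+\frac12)q=-\frac12\Delta q+V_0q+W_0Y,\qquad Y=\mathcal K^\circ\big(\sigma+(1-P)\,2\operatorname{Re}\bar W_0q\big),\\[2pt]
(\mathcal D+1)\sigma=-P\operatorname{Im}(\bar W_0\Delta q+\bar q\Delta W_0)+\tilde P\,(2\operatorname{Re}\bar W_0q).
\end{cases}\tag{7.2}
$$
Let $\mathsf L_\tau$ be its flow on the space of pairs $\mathbf x$ in which $\sigma$ has frequencies in a fixed ball containing the support of $P$.

**Lemma 7.4.** *There exist $\kappa_0>0$, as small as we wish, and a finite rank projection $\mathsf P$ commuting with the flow, such that*
$$
\|\mathsf L_\tau(1-\mathsf P)\|\lesssim e^{-2\kappa_0\tau},\qquad \|\mathsf L_{-\tau}\mathsf P\|\lesssim e^{\kappa_0\tau/2}\qquad(\tau\ge0).
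$$
*Each element of the range of $\mathsf P$ is a limit of pairs $(h,\,P(2\operatorname{Re}\bar W_0h))$ with $h\in C_c^\infty$.*

**Proof.** For $l\ge1$, the derivatives $\nabla^lV_0$ tend to zero at infinity in $L^\infty_zL^r_X$, as one sees by approximating $\rho_0$ by test functions. Also $|Y|\lesssim\langle y\rangle^s\|\mathbf x\|$, and $K$ gains one derivative.

By the decay of $W_0$, for every $\varepsilon>0$ the terms $[\partial^\alpha,V_0]q$ and $W_0Y$ are bounded in the relevant norms by $\varepsilon\|\mathbf x\|+C_\varepsilon|\mathbf x|_R$. Here
$$
|\mathbf x|_R=\|q\|_{L^2(|y|<R)}+\|\mathcal K^\circ\sigma\|_{L^2(|y|<R)} .
$$
The remaining couplings in Lemma 3.2 are triangular: $\|\nabla q\|_{H^3}$ drives $\|q\|_{2,p}$, and both drive $\sigma$. Each of the three quantities is damped. Therefore
$$
\|\mathsf L_\tau\mathbf x\|\le Ce^{-c_0\tau}\|\mathbf x\|+C\int_0^\tau|\mathsf L_{\tau'}\mathbf x|_R\,d\tau' .
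$$
The last term is a compact seminorm, by the Rellich and Ascoli theorems. By the theorem of Hennion [9], an inequality of this form implies that the essential spectral radius of $\mathsf L_1$ is at most $e^{-c_0}$. We take for $\mathsf P$ the spectral projection onto $\{|\lambda|\ge1\}$.

For the last statement, consider the defect $\sigma-P(2\operatorname{Re}\bar W_0q)$. It is annihilated by $\mathcal D+1$. On the range of $\mathsf P$, the defects form a finite dimensional space of band limited functions, and a dilation maps this space onto itself. Their Fourier transforms are therefore supported at the origin. Their integrability forces them to vanish.

Hence $\|\operatorname{Re}\bar W_0q\|_{(s/2)}<\infty$ on the range of $\mathsf P$, and we may cut off and mollify $q$. ∎

**Proposition 7.1.** *For suitable $W(\tau_0)\in C_c^\infty$ and all large $t_0$, the system (7.1) has a global solution that satisfies the bounds of Lemma 7.2 and $\|\mathbf x(\tau)\|\lesssim t^{-\kappa_0}$. The size of the data and of their support may be taken independent of $t_0$.*

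**Proof.** Let $T$ be large. Put $\mathbf x_n=\mathbf x(\tau_0+nT)$ and $\epsilon_n=\epsilon_0e^{-\kappa_0nT}$, where $\kappa_0$ is less than the exponents $c_0$ above.

For $\xi$ in the range of $\mathsf P$ with $\|\xi\|\le\epsilon_0$, take
$$
W(\tau_0)=\chi(y/R)W_0+h_\xi ,
$$
where $h_\xi$ is linear in $\xi$ and given by Lemma 7.4. We choose in turn $T$, the accuracy of $h_\xi$, $\epsilon_0$, $R$ and $t_0$. Then $\mathbf x_0=\xi+\mathbf e_{-1}$, with $\|\mathbf e_{-1}\|/\epsilon_0$ as small as we wish.

We claim that if $\|\mathbf x_m\|\le2\epsilon_m$ for $m\le n$, then the solution continues for one more step and
$$
\mathbf x_{n+1}=\mathsf L_T\mathsf P\mathbf x_n+\mathbf e_n,\tag{7.3}
$$
with $\|\mathbf e_n\|/\epsilon_{n+1}$ uniformly as small as we wish.

We argue by continuity, assuming $\|\mathbf x\|\le C_T\epsilon_n$ during the step. The hypothesis of Lemma 7.2 propagates, by interpolation between this bound and $M_{11}$. By Lemmas 7.2 and 7.3,
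$$
i(\mathcal D+\tfrac12)q=-\tfrac12\Delta q+V_0q+Y'(W_0+q)+O(t^{-c_0}),
$$
where $Y'=V-V_0$ and $Y'-Y=O(\epsilon_n^{1+c_0}+t^{-c_0})$ in the norms needed below.

The term $Y'q$ is not small in $\mathcal X^4$, since $Y'$ is unbounded. We remove it by a phase. Let $\mathcal D\vartheta=Y'$, with $\vartheta=0$ at the beginning of the step, and put $\tilde q=e^{i\vartheta}q$.

The new error terms are of two kinds. Those containing $\nabla\vartheta$ and $q$ are $O(\epsilon_n^{1+c_0})$, by interpolation with the higher norms. Those containing $(e^{i\vartheta}-1)W_0$ are $O(\epsilon_n^{1+c_0})$, because $\langle y\rangle^{2s}W_0\in\mathcal X^k$. By (3.4), the nonlinear terms in the equation for $\sigma$ are of the same order. Hence
$$
(\tilde q,\sigma)(\tau_0+nT+\tau)=\mathsf L_\tau\mathbf x_n+O(\epsilon_n^{1+c_0}+t^{-c_0}).
$$

Multiplication by $e^{-i\vartheta}$ has norm at most $2$ on $\mathcal X^4$. On the finite dimensional range of $\mathsf P$, it tends to the identity as $\epsilon_n\to0$. Since $\|\mathsf L_T(1-\mathsf P)\|\lesssim e^{-2\kappa_0T}$, this closes the continuity argument and proves (7.3).

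Let $\hat{\mathbf e}_n$ be $\mathbf e_n$ multiplied by a continuous cutoff in $\max_{m\le n}\|\mathbf x_m\|/\epsilon_m$, equal to $1$ below $1$ and to $0$ above $2$. The map
$$
\xi\mapsto-\mathsf P\mathbf e_{-1}-\sum_{n\ge0}\mathsf L_{-(n+1)T}\mathsf P\hat{\mathbf e}_n
$$
is continuous and sends the ball $\|\xi\|\le\epsilon_0$ into itself. By Brouwer's theorem it has a fixed point. At that point, induction on $n$ gives
$$
\mathsf P\mathbf x_n=-\sum_{m\ge n}\mathsf L_{-(m+1-n)T}\mathsf P\hat{\mathbf e}_m,\qquad (1-\mathsf P)\mathbf x_n=(1-\mathsf P)\mathbf e_{n-1}.
$$
Hence $\|\mathbf x_n\|\le\epsilon_n$ for all $n$. ∎

We now return to the original variables. Let $u_a$ be given by (2.1) from the solution of (7.1), cut off to $|v-c|\le\eta/2$.

**Proposition 7.2.** *There are potentials $A^a$ that solve the Maxwell equations in the Lorenz gauge with a conserved current $J^a$, and that have the following properties for large $t$.*

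- *The Schrödinger error of $(u_a,A^a)$ and the difference $J(u_a,A^a)-J^a$ are $O(t^{-\infty})$ in every Schwartz seminorm.*
- *$\|\nabla^lA^a\|_\infty\lesssim t^{-1}$ for $l\ge1$, and $\|A^a\|_\infty\lesssim t^{-1/2}$.*
- *$A^a$ is a Coulomb potential outside a ball.*

**Proof.** Let $Q=\lim\|u(t)\|^2$ for the solution of (7.1). The limit is reached at the rate $O(t^{-\infty})$. Let $\psi$ be a radial bump function with integral $1$. Let $J^s$ be the static charge $Q\psi$, switched off during $0\le t\le1$.

The divergence $D$ of $\hat J+J^s$ is supported in $\{t\ge0,\ |x|\le C\langle t\rangle\}$. It has integral zero, and it is $O(t^{-\infty})$ with all its spatial derivatives. Put $m(t)=\int D\,dx$ and $k^0=-\psi\int_t^\infty m$. Solve $\nabla\cdot k=D-m\psi$ in the ball of radius $C\langle t\rangle$ by Bogovskii's formula. Then
$$
J^a=\hat J+J^s-(k^0,k)
$$
is conserved. We take $A^a=\Box^{-1}_{\rm ret}J^a$.

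In $\Omega$, the potential of $J^s$ is $Q/4\pi|x|$. The potential of $(k^0,k)$ at time $t$ involves only times $\gtrsim t$, so it is $O(t^{-\infty})$ there. The usual energy inequality bounds $\chi t^{1/2}\nabla\hat A$ in every $H^k_y$. The cutoff $\Pi_t$ therefore has an effect $O(t^{-\infty})$. By Lemma 7.2, so do $\chi$ and $\zeta$. This proves the first statement.

Lemma 7.2 also gives $\|\nabla_x^l\hat J\|_{L^1}\lesssim t^{-1/4-l/2}$ for $l\ge1$. The bounds on $A^a$ then follow from Kirchhoff's estimate
$$
\||\nabla|^{-1}\sin(t|\nabla|)h\|_\infty\lesssim t^{-1}\|\nabla h\|_{L^1}.
$$
The last statement follows from the finite propagation speed. ∎

## 8. Cauchy problem at infinity and asymptotics for $(u,A)$

It remains to remove the errors in Proposition 7.2. As in [5], the long range part of the perturbation of the potential is absorbed into a phase.

**Lemma 8.1.** *For large $T$ there is a solution of (1.1) on $[T,\infty)$ of the form*
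$$
u=e^{-i\vartheta}u_a+q,\qquad A=A^a+a,
$$
*where $\vartheta$ is real. The function $q$ and the electromagnetic field of $a$ are $O(t^{-\infty})$ in every Schwartz seminorm, and $a$ and $\vartheta$ are $O(t^{-\infty})$ in every $H^k$.*

**Proof.** Let $J'=J(u,A)-J^a$, with charge component $J_0'$. Let $P_0$ be convolution in $x$ with a radial function in $C_c^\infty$ of integral $1$, and let $\mathbb P$ be the Leray projection. We put $a=a^l+a^h$, where
$$
a^l=\Box^{-1}_{\rm adv}P_0J',\qquad a^h_0=(-\Delta)^{-1}(1-P_0)J_0',\qquad a^h=\Box^{-1}_{\rm adv}(1-P_0)\mathbb PJ' .\tag{8.1}
$$
The first formula defines all four components of $a^l$, and the last defines the spatial part of $a^h$. If $u$ solves the Schrödinger equation, then $J'$ is conserved and (8.1) implies the Maxwell equations.

Let $Y=\chi t(a_0^l-v\cdot a^l)$, and define $\vartheta$ by
$$
\mathcal D\vartheta=PY,\qquad \vartheta(\infty)=0 .
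$$
Put $a'=a+\nabla_x\vartheta$. Then $q$ must solve the Schrödinger equation with potential $A$. Its source is, apart from the error of Proposition 7.2,
$$
e^{-i\vartheta}\Big[t^{-1}(1-P)Y+a_0^h-v\cdot a^h+ia'\cdot(\nabla-iv-iA^a)+\tfrac i2\nabla\cdot a'+\tfrac12|a'|^2\Big]u_a .\tag{8.2}
$$

Fix $k\ge4$, and suppose that $\|q\|_{H^k}\le\lambda t^{-N}$ with $\lambda\le1$. In the following estimates the constants are independent of $N$, since only later times are involved.

*High frequencies.* Derivatives of $u_a$ are $O(t^{-1})$ in $L^\infty$. The energy inequality therefore gives $\|a^h\|_{H^k}\lesssim\lambda t^{-N}$. Since $\nabla\cdot a^h=0$, the contribution of $a^h$ to (8.2) is $O(\lambda t^{-1-N})$ in $H^k$.

*Low frequencies.* The part of $t^2P_0J'$ that is linear in $q$ is supported in $\Omega$. By the maximal bounds of Lemma 7.2, it has $[\,\cdot\,]$ norm $O(\lambda t^{1/4-N})$. Lemma 7.1 gives
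$$
[\![\nabla_y(\chi ta^l)]\!]+t^{-1/2}[\![\chi ta^l]\!]\lesssim\lambda t^{1/4-N},\tag{8.3}
$$
and the same with any number of $x$-derivatives. The same bound holds for $[\![(1-P)Y]\!]$, and for $[\![\nabla_y^l\vartheta]\!]$ with $l\ge1$.

In the variables (2.1), each linear term of (8.2) involving $a^l$ or $\vartheta$ is $t^{-2}$ times one of these quantities, times $W$ or $(\nabla-iB)W$. Using the maximal bounds again, we find that these terms are $O(\lambda t^{-1-N})$ in $L^2_\tau H^k_x$ on each window.

*Remaining terms.* The term $|u_a|^2a'$ in $J'$ feeds back into these bounds on $a$ with a factor $O(t^{-1/2})$. All nonlinear terms are $O(t^{C-2N})$, with $C$ independent of $N$. The inhomogeneous terms are $O(t^{-\infty})$.

By Proposition 7.2, the $H^k$ energy estimate for $q$ has growth rate $O(1/t)$. Integrating from $t=\infty$, the new $q$ satisfies
$$
\|q\|_{H^k}\le\big(CN^{-1/2}\lambda+o(1)\big)\,t^{-N}\qquad\text{as }T\to\infty .
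$$
For $N$ and then $T$ large, the map on $(q,a)$ therefore preserves a ball in the above norms. The same estimates show that it is a contraction with $k$ replaced by $k-1$. This gives the solution.

By uniqueness, the solutions obtained for larger $k$ and $N$ agree with it at late times. Their regularity propagates back to time $T$ by the tame energy estimates. The bounds on $x^\alpha q$ follow by induction on $|\alpha|$, since commuting with $x$ produces one derivative and the source is supported in $|x|\lesssim t$.

Thus $J'$ is $O(t^{-\infty})$ in every Schwartz seminorm. The field of $a$ is the advanced solution of the Maxwell equations with current $J'$. By the finite propagation speed, it has the same property. ∎

We can now state the main result.

**Proposition 8.1.** *There exists $\mu_0>0$ with the following property. Let $c\in\mathbb R^3$ satisfy $1<|c|^2<1+\mu_0^2$, and let $\varepsilon>0$. Then there exist a smooth bounded function $W_0\neq0$, a constant $\kappa>0$, and a solution $(u,A)$ of (1.1) in the Coulomb gauge on an interval $[T,\infty)$, such that the following hold.*

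*(1) For each $t$, the wave function $u(t)$ and the magnetic field are Schwartz functions. The electric field is smooth, and outside the unit ball it is the sum of the Coulomb field of the total charge and a Schwartz function. Moreover $A(t)$ and $\partial_tA(t)$ belong to $H^\infty$, and $\|u(t)\|\le\varepsilon$.*

*(2) The solution is asymptotically self-similar:*
$$
\sup_y\big|\,t\,|u(t,ct+t^{1/2}y)|-|W_0(y)|\,\big|\lesssim t^{-\kappa}.
$$
*In particular, $t\|u(t)\|_{L^\infty}\to\|W_0\|_{L^\infty}>0$.*

*(3) The measures $t^3|u(t,tv)|^2dv$ converge weakly to a measure $m$. For all small $\varrho$, it satisfies $m(\{|v-c|\le\varrho\})\ge\kappa\varrho$.*

*(4) There is no $w_+\in L^2\cap L^3$ for which (1.2) holds. In particular, $(u,A)$ is not in the range of any modified wave operator whose asymptotic states have Fourier transform in $H^{1/2}$.*

**Proof.** After a rotation, we may assume that $c$ is as in Section 2. Take the solution of Lemma 8.1, and pass to the Coulomb gauge by means of the function $\Delta^{-1}\nabla\cdot A$. The gradient of this function lies in $H^\infty$, so $u$ remains a Schwartz function. The charge is at most $t_0^{-1/2}\|W(\tau_0)\|^2$, and $t_0$ may be taken arbitrarily large. This proves (1).

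Part (2) follows from Proposition 7.1 and Lemma 8.1.

For (3), let $f(v)$ be a test function. The continuity equation gives
$$
\frac d{d\tau}\Big(t^{-1/2}\int f\rho\,dy\Big)=t^{-1/2}\int\nabla_yf\cdot j_B\,dy+O(t^{-\infty}).
$$
The norm $\|\nabla f\|_{\infty,2}$ is invariant under dilations. By Lemma 7.2, the integral of $\|j_B\|_{1,2}$ over a window is bounded. Hence $m$ exists, and
$$
\Big|\int f\,dm-t^{-1/2}\int f\rho\,dy\Big|\lesssim t^{-1/2}\big(\|\nabla f\|_{\infty,2}+\|f\|_\infty\big).
$$
Take $f=\chi(t^{1/2}(v-c)/R)$. By (2),
$$
\int f\,dm\ge t^{-1/2}\Big(\int\chi(y/R)|W_0|^2dy-C-o(1)\Big),
$$
where $C$ is independent of $R$. Since $W_0\notin L^2$, the bracket exceeds $1$ for some fixed $R$ and all large $t$. This proves (3), with $\varrho\sim Rt^{-1/2}$.

Finally, suppose that (1.2) holds with $w_+\in L^3$. Then $dm=|w_+|^2dv$, and Hölder's inequality gives $m(\{|v-c|\le\varrho\})=o(\varrho)$. This contradicts (3). Since $H^{1/2}\subset L^2\cap L^3$, this proves (4). ∎

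**Remark 8.1.** The system is invariant under time translations, and the conclusions that $t\|u(t)\|_{L^\infty}$ has a positive limit and that (1.2) fails do not depend on the origin of time. The data in (1) may therefore be posed at $t=0$. The solution extends to negative times by [15].

**Remark 8.2.** The charge is small, but the data are not small in the scale invariant weighted norms, since the packet has charge of order $t^{-1/2}$ and width of order $t^{1/2}$. The result is thus compatible with modified scattering for data that are small in such norms. We make no claim about the stability of these solutions under general perturbations.
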